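\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[left=1in,right=1in,top=1.1in,bottom=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\be}{\mathbf E}
\newcommand{\bp}{\mathbf P}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\der}{\delta}
\newcommand{\1}{\mathbf 1}
\newcommand{\sr}{\mathsf r}
\newcommand{\sd}{\mathsf d}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

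\begin{document}

\title[Equations with H\"older coefficients of arbitrary order]{Young differential equations\\ with H\"older coefficients of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions to $dy_t=\si(y_t)\,dB_t$, where $B$ is a $d$-dimensional fractional Brownian motion with Hurst parameter $H\in(1/2,1)$ and $\si$ is elliptic and $\ka$-H\"older, for every $\ka>0$. Young integration requires $H(1+\ka)>1$. When $y$ is real valued, we prove that the solutions obtained by smoothing $\si$ converge in law, to a limit which does not depend on the smoothing. In higher dimension the same holds once a deterministic drift is added to the smoothed equations. This drift is a fractional counterpart of It\^o's correction, and it cannot in general be omitted when $\ka<(1-H)/(2H)$. The proofs rest on an induction on scales for conditional transition kernels.
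\end{abstract}

\maketitle

\section{Introduction}

Fix $T>0$ and let $B$ be a $d$-dimensional fractional Brownian motion with Hurst parameter $H\in(1/2,1)$. Given $a\in\R^m$ and vector fields $\si^1,\dots,\si^d$ on $\R^m$, which form the columns of a matrix $\si$, we study the equation
\begin{equation}\label{eq:main}
y_t=a+\sum_{i=1}^d\int_0^t\si^i(y_u)\,dB^i_u,\qquad t\in[0,T].
\end{equation}
If $\si$ is bounded and $\ka$-H\"older with $H(1+\ka)>1$, the integrals are Young integrals and solutions exist \cite{FV,Ly}. The pathwise theory stops at this line: below it, Davie \cite{Da} has exhibited deterministic signals for which there is no solution.

Le\'on, Nualart and Tindel \cite{LNT} asked whether \eqref{eq:main} can be defined and solved when the coefficient is merely H\"older continuous. They crossed the Young threshold for coefficients which behave like $|\xi|^\ka$ near the origin and are regular elsewhere; see \cite{CT} for rough signals. Other irregular coefficients have been treated by a Lamperti or Doss change of variables \cite{GLT,HTV}, which needs a single noise or a special structure. For a general elliptic $\si$, the best results in the literature known to us are those of Matsuda and Perkowski \cite{MP} and of Matsuda and Mayorcas \cite{MM}. The latter gives pathwise uniqueness for $\ka>1/(2H)$, which is inside the Young range. Uniqueness in law has been obtained for singular drifts \cite{BM} and for It\^o heat equations with elliptic H\"older coefficients \cite{Ha}, but in those problems the meaning of the noise term is not in question. In this paper we treat elliptic coefficients of every order $\ka>0$.

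The Brownian case shows what one can hope for. Let $\si_n$ be smooth approximations of $\si$ and consider
\begin{equation}\label{eq:approx}
dy^n_t=\si_n(y^n_t)\,dB_t+b_n(y^n_t)\,dt,\qquad y^n_0=a.
\end{equation}
For $H=1/2$ the analogue of Young's integral is that of Stratonovich. If $m=1$ and $b_n=0$, the generator is $\frac12|\si_n|\partial(|\si_n|\partial)$, and $y^n$ converges in law. If $m\ge2$, one takes $b_n=-\frac12\sum_i\nabla\si_n^i\,\si_n^i$. This drift need not converge, but it turns \eqref{eq:approx} into an It\^o equation, and $y^n$ converges in law by the theorem of Stroock and Varadhan \cite{SV}. Both arguments use the Markov property, and the second uses an explicit formula for $b_n$. Neither is available for $H>1/2$.

Our approach comes from the following heuristic. Cut a time interval into $N$ steps of length $\tau$, and suppose that on each step the solution differs from $y_s+\si(y_s)(B_t-B_s)$ by an error of size $D\tau^H$, with $D$ small. These errors accumulate in two ways.

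\smallskip\noindent\textit{(i)} Their centred parts, including their correlation with the slow components of the noise, add up to about $D(N\tau)^H$. The relative error is thus about the same at scale $N\tau$ as at scale $\tau$, which is harmless for any $\ka>0$.

\smallskip\noindent\textit{(ii)} Their means add up to $ND\tau^H$, so the relative error is multiplied by $N^{1-H}$. With $D=\tau^{H\ka}$, controlling this term is exactly Young's condition.

\smallskip\noindent
The only obstruction is therefore a deterministic drift. It can always be subtracted, and in dimension one it cancels by symmetry.

To state the results, call a probability measure on continuous paths $(y,B)$ a \emph{controlled solution} of \eqref{eq:main} if $B$ is a fractional Brownian motion, $y_0=a$, and two further conditions hold. First, for each $t$, the path $y|_{[0,t]}$ is conditionally independent of $B$ given $B|_{[0,t]}$. Second, for some $\beta>0$ and some finite random variable $K$,
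\begin{equation}\label{eq:controlled}
|y_t-y_s-\si(y_s)(B_t-B_s)|\le K|t-s|^{H+\beta},\qquad 0\le s<t\le T.
\end{equation}
Let $\si$ be bounded, uniformly elliptic and $\ka$-H\"older, with $\ka>0$ arbitrary. An \emph{approximating sequence} is a sequence $\si_n\in C_b^\infty$ which converges uniformly to $\si$ and is bounded in $\ka$-H\"older norm. We prove the following.

\smallskip\noindent\textbf{(1)} Let $m=1$, with $d$ arbitrary, and $b_n=0$. For every approximating sequence, $(y^n,B)$ converges in law. The limit is a controlled solution which does not depend on the sequence, and it is a H\"older continuous function of $\si$ (Theorem \ref{thm:1d}).

\smallskip\noindent\textbf{(2)} Let $m$ be arbitrary. There are controlled solutions $\bp_a$, $a\in\R^m$, with the following property. For every approximating sequence one can find smooth deterministic vector fields $b_n$ such that the law of $(y^n,B)$ converges to $\bp_a$ for all $a$ (Theorem \ref{thm:multi}).

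\smallskip\noindent\textbf{(3)} If $\ka<(1-H)/(2H)$, the drifts in (2) cannot in general be omitted: already for $m=2$, the solutions with $b_n=0$ may fail to be tight (Proposition \ref{prop:div}).

\smallskip
These are results in law, and we make no claim about pathwise uniqueness. The expansion \eqref{eq:controlled} does not see a drift, so it does not characterize the solution by itself. Accordingly, when $m\ge2$, the family $(\bp_a)$ involves a choice, comparable to the choice between It\^o and Stratonovich. Remark \ref{rem:mean} shows that this choice only concerns the mean displacement.

The induction on scales is in the spirit of the renormalization group of Bricmont and Kupiainen \cite{BK,Ku}, and the form of (2) is familiar from singular stochastic PDEs \cite{Hai}. We also use Lindeberg's replacement method, the representation of fractional noise by Ornstein--Uhlenbeck processes \cite{CC}, the one-step Euler argument of \cite{FP}, F\"ollmer's entropy bound \cite{Fo}, and a duality for monotone flows as in \cite{Si}. The proof of (3) is a variant of Furstenberg's spectral argument \cite{Fu}.

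Section \ref{sec:noise} decomposes the noise into independent pieces. Section \ref{sec:scales} contains the main estimate, which passes from one scale to the next. It is applied in dimension one in Section \ref{sec:1d} and in general dimension in Section \ref{sec:multi}. Section \ref{sec:examples} treats power type coefficients and proves (3).

\smallskip\noindent\textbf{Notations:} We set $\der f_{st}=f_t-f_s$, and $\der f_I=\der f_{st}$ if $I=[s,t]$. The distance from $t$ to the endpoints of $I$ is $\rho_I(t)$. We write $\|f\|_\ga$ for the $\ga$-H\"older seminorm, $\|\nu\|$ for the total variation norm of a signed measure, and $d_P$ for the Prokhorov distance. The constants $c$, $C$ and those in $\lesssim$ depend only on $H,m,d$ and on the numbers $\ka,M$ of Hypothesis \ref{hyp}, and also on $T$ in statements about laws on $[0,T]$. They never depend on the drift or on derivatives of $\si$.

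\section{A decomposition of fractional Brownian motion}\label{sec:noise}

This section provides our substitute for the Markov property. Driving paths are considered up to additive constants.

\subsection{Splitting the noise}
Let $I$ be a bounded interval or $\R$. For $\la>0$, let $G^I_\la$ be the Green function of $\la^2-\partial_t^2$ on $I$ with Dirichlet conditions, extended by zero. Thus, for $s\le t$ in the interval concerned,
\[
G^\R_\la(s,t)=\frac{e^{-\la(t-s)}}{2\la},\qquad
G^{[0,\tau]}_\la(s,t)=\frac{\sinh(\la s)\sinh(\la(\tau-t))}{\la\sinh(\la\tau)}.
\]
Set $C_I=c_H\int_0^\infty G^I_\la\,\la^{2-2H}d\la$, with $c_H$ chosen so that $C_\R(s,t)=H(2H-1)|t-s|^{2H-2}$. Let $B^I$ be the continuous centred Gaussian process with independent coordinates, each of which has a distributional derivative with covariance $C_I$. Then $B^\R=B$, and $B^I$ is constant on each side of $I$.

For an interval $J$ of length at most $1/e$, and continuous paths $\theta,h$ which are $C^2$ in its interior, we define
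\[
|\theta|_J=\sup_{t}\frac{|\theta'_t|+\rho_J(t)|\theta''_t|}{\rho_J(t)^{H-1}\log(1/\rho_J(t))},\qquad
\|h\|_J=|J|^{1-H}\sup_{t}\big(|h'_t|+\rho_J(t)|h''_t|\big).
\]
Note that $|h|_J\le\|h\|_J$, and that $|\theta|_{J'}\le|\theta|_J$ if $J'\subset J$.

\begin{lemma}\label{lem:split}
Let $I_1,\dots,I_N$ be bounded subintervals of $I$ with disjoint interiors.

\noindent\emph{(i)} We have $0\le C_I\le C_\R$ and $|\partial_tC_I(s,t)|\lesssim|t-s|^{2H-3}$. If $I$ is bounded, $\der B^I_I$ has covariance $v_H|I|^{2H}\mathrm{Id}$, with $v_H>0$.

\noindent\emph{(ii)} One can write $B^I=\vt+\sum_kB^{I_k}$, where the summands are independent continuous centred Gaussian processes. We call $\vt$ the remainder.

\noindent\emph{(iii)} If $J=I_k$ has length at most $1/e$, then $\bp(|\vt|_J>1)\lesssim\exp(-c\log^2|J|)$.
\end{lemma}

\begin{proof}
The explicit formulas give $0\le G^I_\la\le G^\R_\la$ and $|\partial_tG^I_\la(s,t)|\le e^{-\la|t-s|}$. Together with scaling, this proves (i). Next, $G^I_\la$ is the covariance of an Ornstein--Uhlenbeck process $Z$, pinned to zero at the endpoints of $I$ if there are any. Given its values outside the interiors of the $I_k$, its pieces on these intervals are independent, with covariances $G^{I_k}_\la$. So $G^I_\la-\sum_kG^{I_k}_\la$ is a covariance, and (ii) follows by integration in $\la$.

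On $J=[u,v]$, the covariance $C_I-C_J$ of $\vt'$ is dominated, as a quadratic form, by $C_\R-C_J$. Moreover $G^\R_\la-G^J_\la$ is the covariance of
\[
t\longmapsto\frac{Z_u\sinh(\la(v-t))+Z_v\sinh(\la(t-u))}{\sinh(\la|J|)},
\]
with $Z$ stationary. The $i$-th derivative of this process has variance $\lesssim\la^{-1}(\la+|J|^{-1})^{2i}e^{-2\la\rho_J(t)}$. Integrating in $\la$, we get $\be|\vt^{(i+1)}_t|^2\lesssim\rho_J(t)^{2H-2-2i}$ for $i=0,1,2$. By Sobolev embedding and Gaussian concentration, the supremum of $|\vt'|+\rho_J|\vt''|$ on $\{r/2\le\rho_J\le r\}$ exceeds $r^{H-1}\log(1/r)$ with probability $\lesssim\exp(-c\log^2r)$. Summing over dyadic $r$ gives (iii).
\end{proof}

\subsection{Shifts of the noise}
We need to shift $B^J$ by deterministic paths and by adapted ones.

\begin{lemma}\label{lem:shift}
\emph{(i)} If $F$ is measurable and $|F|\le1$, the $n$-th derivative of $\la\mapsto\be F(B^J+\la h)$ is bounded by $C_n\|h\|_J^n$.

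\noindent\emph{(ii)} Let $h$ be adapted to $B^J$, with $|h'|\le A$ and $|\der h'_{st}|\le A(|t-s|/|J|)^{1/2}$ for a constant $A$. Then $\|\Law(B^J+h)-\Law(B^J)\|\lesssim A|J|^{1-H}$.
\end{lemma}

\begin{proof}
The operator with kernel $C_J$ is a multiple of $(-\Delta_J)^{1/2-H}$, where $\Delta_J$ is the Dirichlet Laplacian. By Fourier series, the squared Cameron--Martin norm $\|h\|^2_{\mathcal H}$ is therefore a multiple of $\int_J\int_\R|f(t+r)-f(t)|^2|r|^{-2H}dr\,dt$, where $f$ is the odd periodic extension of $h'$. Suppose that $|h'|\le A$, and that $|\der h'_{t,t+r}|\lesssim A(|r|/\rho_J(t))^{1/2}$ for $|r|\le\rho_J(t)/2$. The inner integral is then $\lesssim A^2\rho_J(t)^{1-2H}$, so that $\|h\|_{\mathcal H}\lesssim A|J|^{1-H}$. This covers both cases, and (i) follows from the Cameron--Martin formula.

For (ii), assume first that there is a partition $(s_i)$ of $J$ such that $h$ up to time $s_{i+1}$ is a function of $B^J$ up to time $s_i$. Write $B^J=\sum_iB_i$, where $B_i$ is the increment of the martingale $s\mapsto\be[B^J\mid B^J_u,\,u\le s]$ between $s_i$ and $s_{i+1}$. The $B_i$ are independent, and their Cameron--Martin spaces form an orthogonal decomposition of $\mathcal H$. The component $h_i$ of $h$ depends only on $h$ up to time $s_{i+1}$, hence on the $B_l$ with $l<i$. By the chain rule, the relative entropy of $\Law(B^J+h)$ with respect to $\Law(B^J)$ is $\frac12\sum_i\be\|h_i\|^2_{\mathcal H}=\frac12\be\|h\|^2_{\mathcal H}$. Pinsker's inequality gives the claim. In general, delay $h'$ by a small time, which preserves the assumptions, and use the lower semicontinuity of total variation under weak convergence.
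\end{proof}

\section{Transition kernels across scales}\label{sec:scales}

\subsection{Setting}
Our standing assumption on the coefficient is the following.

\begin{hypothesis}\label{hyp}
For some $\ka\in(0,1]$ and $M\ge1$, the map $\si:\R^m\to\R^{m\times d}$ satisfies $\|\si\|_\infty+\|\si\|_\ka\le M$ and $\si\si^*\ge M^{-1}\mathrm{Id}$.
\end{hypothesis}

A \emph{smooth equation} is a pair $E=(\si,b)$ of $C_b^\infty$ functions, where $\si$ satisfies Hypothesis \ref{hyp} with the fixed constants $\ka,M$. For a signal $x$ of H\"older exponent $\ga>1/2$, the Young equation $dy=\si(y)dx+b(y)dt$ generates a flow of diffeomorphisms \cite{FV}. We denote by $\Phi^E_J(z,x)$ the solution at the end of $J$ when it starts from $z$ at the beginning, and we set
\[
R_{st}=\der y_{st}-\si(y_s)\,\der x_{st}.
\]
The law of $(y,B)$ on $[0,T]$, for $x=B$ and $y_0=a$, is denoted by $\bp^E_a$.

We fix the exponents
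\[
\al=\frac{\ka H(1-H)}5,\qquad\beta=\frac{\al(H-1/2)}{10},\qquad\eta=\frac\beta{10},\qquad\ep=\frac{\al\eta}{100}.
\]
Starting from a small $\tau_0$, we define for $j\ge1$
\[
N_j=\lceil\tau_{j-1}^{-\eta}\rceil,\qquad\tau_j=\tau_{j-1}/N_j,
\]
and for $j\ge0$ we set $\ell_j=\tau_j^H$ and $L_j=\log(1/\tau_j)$. A \emph{block of level $j$} is an interval $[k\tau_j,(k+1)\tau_j]$. A quantity is \emph{negligible} at level $j$ if it is $\lesssim\exp(-cL_j^2)$. This property survives multiplication by a fixed power of $1/\tau_j$, and summation over the levels $i\ge j$.

The number $\tau_0$ is chosen last, depending only on $H,\ka,M,m,d$. It is so small that constants are absorbed by $L_j$, that powers of $L_j$ are absorbed by the finitely many positive powers of $1/\tau_j$ which occur below, and that negligible quantities are at most $\tau_j^5$. In particular $N_j\le\tau_j^{-\eta}$, $j\le L_j$ and $\tau_{j-1}^2\le\tau_j\le\tau_{j-1}^{1+\eta}$.

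Let $J$ be a block of level $j$. A path $\theta$ on $J$ is \emph{admissible} if $|\theta|_J\le L_j$. For such a path and a matrix $A$, we introduce the Markov kernels
\[
\Pi^E_j(\theta;z)=\Law\big(\Phi^E_J(z,\theta+B^J)\big),\qquad
\Gamma^A_j(\theta;z)=\Law\big(z+A\,\der(\theta+B^J)_J\big).
\]
With suprema taken over all $z$ and all admissible $\theta$, we set
\[
\sr_j(E)=\sup\|\Pi^E_j(\theta;z)-\Gamma^{\si(z)}_j(\theta;z)\|,\qquad
\sd_j(E,E')=\sup\|\Pi^E_j(\theta;z)-\Pi^{E'}_j(\theta;z)\|.
\]
We say that $E$ is \emph{$j$-regular} if $\sr_i(E)\le\tau_i^\al$ for all $i\ge j$.

If $A,A'$ are constant matrices satisfying Hypothesis \ref{hyp} and $\xi$ is a standard Gaussian vector, then
\begin{equation}\label{eq:gauss}
\|\Law(z+sA\xi)-\Law(z'+sA'\xi)\|\lesssim s^{-1}|z-z'|+|A-A'|.
\end{equation}
An admissible path satisfies $|\der\theta_{st}|\lesssim|t-s|^H\log^2|t-s|$. Hence
\begin{equation}\label{eq:gauss2}
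\|\Gamma^A_j(\theta;z)-\Gamma^{A'}_j(\theta;z')\|\lesssim\ell_j^{-1}|z-z'|+L_j^2|A-A'|.
\end{equation}

\subsection{Regularity estimates}
We first check that every smooth equation is regular at sufficiently fine levels.

\begin{lemma}\label{lem:base}
Let $\ga\in(1/2,H)$ and $|J|\le1$. Let $y$ solve $E$ on $J$ from $z$, with $x=\theta+B^J$ and $\|\theta\|_\ga<\infty$. Suppose that $|R_{st}|\le K|t-s|$ and $|\der\si(y)_{st}|\le K|t-s|^\ga$ for a random variable $K$. Then
\[
\big\|\Law(\Phi^E_J(z,x))-\Law(z+\si(z)\der x_J)\big\|\lesssim\be[K^2]^{1/2}(1+\|\theta\|_\ga)|J|^{1-H}.
\]
In particular $\sr_j(E)\le C_E\tau_j^{1-H}$, for a constant $C_E$ depending on $E$.
\end{lemma}

\begin{proof}
Take $J=[0,\tau]$, and set $s_i=\tau(1-2^{-i})$ and $Z_i=y_{s_i}+\si(y_{s_i})\der x_{s_i\tau}$. Then $Z_0=z+\si(z)\der x_J$ and $Z_i\to y_\tau$. Let $J'=[s_{i+1},\tau]$, split off $B^{J'}$ by Lemma \ref{lem:split}, and condition on the remainder. This fixes $y$ up to time $s_{i+1}$, as well as $V=\der x_{J'}-\der B^{J'}_{J'}$. Now $Z_i$ and $Z_{i+1}$ are affine functions of $\der B^{J'}_{J'}$. Their linear parts differ by $\der\si(y)_{s_is_{i+1}}$, and their constant parts by $R_{s_is_{i+1}}+\der\si(y)_{s_is_{i+1}}V$. Since $\be[|V|^2]^{1/2}\lesssim(1+\|\theta\|_\ga)|J'|^\ga$ and $2\ga>1$, \eqref{eq:gauss} gives
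\[
\|\Law(Z_{i+1})-\Law(Z_i)\|\lesssim\be[K^2]^{1/2}(1+\|\theta\|_\ga)|J'|^{1-H}.
\]
Summing over $i$ proves the first claim. The classical Young estimates \cite{FV} allow us to take for $K$ a polynomial in $\|x\|_\ga$, with coefficients depending on $E$. As $\|\theta\|_\ga\lesssim1$ for admissible $\theta$, the second claim follows.
\end{proof}

Regularity is a statement about laws. The next result turns it into a bound on the paths.

\begin{proposition}\label{prop:path}
Let $E$ be $j$-regular and let $I$ be a block of level $j$. Let $y$ solve $E$ on $I$ from a given point, with $x=\theta+B^I$ and $\theta$ admissible. Outside an event which is negligible at level $j$, we have for all $s<t$ in $I$
\begin{equation}\label{eq:path}
|R_{st}|\le|t-s|^{H+\beta},\qquad|\der x_{st}|+|\der y_{st}|\le|t-s|^H\log^3\frac1{t-s}.
\end{equation}
The same holds for $x=B$.
\end{proposition}

\begin{proof}
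By the Gaussian modulus of continuity, we may assume that $|\der x_{st}|\lesssim|t-s|^H\log^2|t-s|$ on $I$. It then suffices to prove the first bound. The case $x=B$ follows by conditioning on the remainder.

\smallskip\noindent\emph{Step 1: Blocks.} Let $J\subset I$ be a block of level $i\ge j$. As $\eta$ is small compared with $\al$, there is $i'>i$ such that $n=\tau_i/\tau_{i'}$ lies in $[\tau_i^{-\al/4},\tau_i^{-\al/3}]$. Let $J_1,\dots,J_n$ be the blocks of level $i'$ in $J$, and write $\ell=\ell_{i'}$ and $L=L_{i'}$. Decompose $B^I=\vt+\sum_kB^{J_k}$ and condition on $\vt$. Outside a negligible event, $\bar\theta=\theta+\vt$ is admissible on every $J_k$.

Let $z_k$ be the value of $y$ at the beginning of $J_k$, and set $\zeta_k=\der y_{J_k}-\si(z_k)\der\bar\theta_{J_k}$. Given the earlier blocks, the law of $\zeta_k$ is within $\tau_{i'}^\al$ of a centred Gaussian law with covariance $\lesssim\ell^2$. Hence, outside an event negligible at level $i$, the following three facts hold.
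\begin{itemize}
\item At most $L$ indices $k$ satisfy $|\zeta_k|>\ell L$. Indeed the contrary has probability at most $(2n\tau_{i'}^\al)^L$.
\item $|\sum_k\zeta_k\1_{\{|\zeta_k|\le\ell L\}}|\le2\sqrt n\,\ell L^2$. This follows from Azuma's inequality, as the conditional means are at most $\ell L\tau_{i'}^\al$.
\item $|\sum_k\der B^{J_k}_{J_k}|\le\sqrt n\,\ell L$, and each term is at most $\ell L$.
\end{itemize}
Suppose in addition that $|R_{J_k}|\le\tau_{i'}^{H+2\beta}$ for all $k$. Then $\zeta_k$, $\der y_{J_k}$ and $\der\bar\theta_{J_k}$ are all $\lesssim\ell L^2$. From
\[
R_J=\sum_k\zeta_k+\sum_k(\si(z_k)-\si(z_1))\,\der\bar\theta_{J_k}-\si(z_1)\sum_k\der B^{J_k}_{J_k}
\]
we get
\[
|R_J|\lesssim\sqrt n\,\ell L^3+n(n\ell L^2)^\ka\ell L^2\lesssim n^{1/2-H}\ell_iL^3.
\]
By the choice of $\beta$, this yields $|R_J|\le\tau_i^{H+2\beta}$.

Thus, outside a negligible event, the bound on the $J_k$ implies the bound on $J$. By a union bound, this implication holds for all blocks $J\subset I$ of all levels at once. Since $E$ is smooth, almost surely $|R_J|\le|J|^{H+2\beta}$ for all sufficiently short $J$. Downward induction on the level extends this bound to every block in $I$.

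\smallskip\noindent\emph{Step 2: Chaining.} Let $i\ge j$ be the first level with $\tau_i\le t-s$. Up to its endpoints, $[s,t]$ is a union of non-overlapping blocks, with at most $2\tau_l^{-\eta}$ of them at each level $l\ge i$. Summing over these blocks shows that the oscillation of $y$ on $[s,t]$ and the sum of the $|\der x_J|$ are $\lesssim\tau_i^{H-2\eta}$. Therefore $|R_{st}|\lesssim\tau_i^{H+2\beta-\eta}+\tau_i^{(1+\ka)(H-2\eta)}$, and so $|R_{st}|\le\tau_i^{H+\beta}$.
\end{proof}

\subsection{Passing to the next scale}
In this subsection $j\ge1$ is fixed, and we write $\tau,\ell,L,N$ for $\tau_j,\ell_j,L_j,N_j$. Let $\chi$ be the projection of $\R^m$ on the ball with centre $0$ and radius $\ell L^3$. The truncated mean displacement of $E$ is
\[
\mu^E_j(z)=\be\big[\chi(\Phi^E_{[0,\tau]}(z,B)-z)\big].
\]
It vanishes if $\si$ is constant and $b=0$. Let $U_a$ be the ball with centre $a$ and radius $\ell^{1/2}$, and let $2U_a$ be the concentric ball of twice that radius. A function $w:\R^m\to\R^m$ is \emph{$D$-balanced near $a$} if
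\begin{equation}\label{eq:bal}
\Big|\int w\cdot\phi\Big|\le D\ell\int\big(\ell\,|\nabla\phi|+N^{-1}|\phi|\big)\qquad\text{for all }\phi\in C^1_c(U_a;\R^m).
\end{equation}
This expresses that $w$ may have size $D\ell$, but that its averages on scales larger than $\ell$ are smaller. We can now state the main estimate.

\begin{proposition}\label{prop:step}
Let $E,E'$ be $j$-regular, and let $a\in\R^m$ and $\tau^3\le D\le\tau^\al$. Assume that
\[
\|\Pi^E_j(\theta;z)-\Pi^{E'}_j(\theta;z)\|\le D
\]
for all admissible $\theta$ and all $z\in U_a$, and that $\mu^E_j-\mu^{E'}_j$ is $D$-balanced near $a$. Then, for every $\theta$ which is admissible at level $j-1$,
\[
\|\Pi^E_{j-1}(\theta;a)-\Pi^{E'}_{j-1}(\theta;a)\|\le\tau^{-\ep}D.
\]
\end{proposition}

\begin{proof}
Set $A=\si(a)$. Divide a block $I$ of level $j-1$ into blocks $I_1,\dots,I_N$ of level $j$, and write $B^I=\vt+\sum_kB^{I_k}$. Let $x=\theta+B^I$, and let $\theta_k$ be the restriction of $\theta+\vt$ to $I_k$. Outside a negligible event, $|\theta_k|_{I_k}\le L_{j-1}+1\le L-1$ for all $k$. Conditioning on $\vt$, we obtain, up to a negligible error,
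\begin{equation}\label{eq:CK}
\Pi^E_{j-1}(\theta)=\be\big[\Pi^E_j(\theta_1)\cdots\Pi^E_j(\theta_N)\big],
\end{equation}
and similarly for $E'$. Negligible errors are smaller than $D$, and we omit them from now on.

\smallskip\noindent\emph{Step 1: Linearization.} If $\theta_k$ is admissible and $z\in U_a$, let $P(\theta_k;z)$ be the image of $\Pi^E_j(\theta_k;z)$ under $z'\mapsto z+\chi(z'-z)$. Otherwise let $P(\theta_k;z)=\Gamma^A_j(\theta_k;z)$. Define $P'$ in the same way from $E'$, with the same matrix $A$. Since $N\ell L^3<\ell^{1/2}$, a chain started from $a$ with truncated steps stays in $U_a$. By Proposition \ref{prop:path}, we may thus replace the kernels in \eqref{eq:CK} by $P$, and those of $E'$ by $P'$.

The signed kernel $\Delta=P-P'$ has mass zero and total variation at most $D$, and $\Delta(\theta_k;z)$ is supported within distance $\ell L^3$ of $z$. By regularity and \eqref{eq:gauss2}, both $P$ and $P'$ are within $3\tau^\al$ of $\Gamma^A_j$, uniformly in $\theta_k$ and $z$. Write the difference of the two products as a telescoping sum of $N$ terms, each with one factor $\Delta$. Replacing all the other factors by $\Gamma^A_j$ costs at most $3N^2\tau^\al D\le D$.

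Let $I_-$ and $I_+$ be the parts of $I$ before and after $I_k$. For a measurable $f$ with $|f|\le1$, we are left with $\sum_kS_k$, where
\[
S_k=\be\int\Delta(\theta_k;Y,dz)\,f(z+A\,\der x_{I_+}),\qquad Y=a+A\,\der x_{I_-}.
\]
Clearly $|S_1|+|S_N|\le2D$. For $1<k<N$, set $n=\min(k-1,N-k)$. We shall show that
\begin{equation}\label{eq:Sk}
|S_k|\lesssim\tau^{-\ep/2}L^6D\,(N-k)^{-H}n^{H-1}.
\end{equation}
Since $\sum_k(N-k)^{-H}n^{H-1}\lesssim\log N$, this will prove the proposition.

\smallskip\noindent\emph{Step 2: Taylor expansion.} The term $S_k$ only involves the process $B^I-B^{I_k}$. By Lemma \ref{lem:split}, this process has the law of the sum of $B^{I_-}$, $B^{I_+}$ and an independent remainder. Splitting each vector $\der B^{I_\pm}_{I_\pm}$ into two independent halves, we may write
\[
\der x_{I_\pm}=\omega_\pm+\zeta_\pm.
\]
Here $\zeta_-$, $\zeta_+$ and $(\theta_k,\omega_-,\omega_+)$ are independent and Gaussian, and $\zeta_\pm$ is centred with covariance $\frac12v_H|I_\pm|^{2H}\mathrm{Id}$. For each coordinate, the covariance matrix of $(\omega_-,\omega_+)$ is bounded above and below by multiples of $\mathrm{diag}(|I_-|^{2H},|I_+|^{2H})$.

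Let $F(z)=\be f(z+A\zeta_+)$. By ellipticity, $|\nabla^iF|\lesssim|I_+|^{-iH}$ for $i=1,2$. As $\Delta$ has mass zero, Taylor's formula gives
\begin{equation}\label{eq:taylor}
S_k=\be\big[u(\theta_k,Y)\cdot\nabla F(Y+A\omega_+)\big]+O\big(L^6D(N-k)^{-2H}\big),
\end{equation}
where $u(\theta_k,z)=\int(z'-z)\Delta(\theta_k;z,dz')$. The error term satisfies \eqref{eq:Sk}.

\smallskip\noindent\emph{Step 3: Removing the memory.} We first claim that, if two paths $\theta^0$ and $\theta^1$ satisfy $|\theta^i|_{I_k}\le L-1$, then
\begin{equation}\label{eq:lip}
|u(\theta^1,z)-u(\theta^0,z)|\lesssim\tau^{-\ep/2}D\,\ell L^3\,\|\theta^1-\theta^0\|_{I_k}.
\end{equation}
Let $e$ be the difference $\theta^1-\theta^0$, normalized so that $\|e\|_{I_k}=1$. Let $\theta^s$ be a point of the segment joining the two paths, and set $g(\la)=u(\theta^s+\la e,z)/(\ell L^3)$. For $|\la|\le1$ the path $\theta^s+\la e$ is admissible. Hence $|g|\le D$ on $[-1,1]$, while $|g^{(p)}|\le C_p$ by Lemma \ref{lem:shift}(i). The Landau--Kolmogorov interpolation inequality gives $|g'(0)|\le C_pD^{1-1/p}$. Taking $p\ge6/\ep$ and recalling that $D\ge\tau^3$, we get \eqref{eq:lip}.

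Next, we regress $\vt|_{I_k}$ on $(\omega_-,\omega_+)$. This gives $\vt|_{I_k}=\vt^\perp+h$, where $\vt^\perp$ is independent of $(\omega_\pm,\zeta_\pm)$. Coordinatewise,
\[
h'_t=\sum_\pm\xi_\pm\int_{I_\pm}C_I(s,t)\,ds,
\]
where the $\xi_\pm$ are centred Gaussian variables with variance $\lesssim|I_\pm|^{-2H}$. By Lemma \ref{lem:split}(i), the integral is $\lesssim|I_\pm|^{2H-1}$ and its derivative in $t$ is $\lesssim\rho_{I_k}(t)^{2H-2}$. Thus $\|h\|_{I_k}\lesssim Ln^{H-1}$ outside a negligible event. Since $\rho_I\ge n\tau$ on $I_k$, we also have $\|\theta\|_{I_k}\le L^2n^{H-1}$.

Let $\tilde h$ be a copy of $h$, and let $\tilde\theta$ be a copy of the remainder of $I$ in $\R$. We take them independent of each other and of everything else. Outside a negligible event they obey the same bounds as $h$ and $\theta$. The path $\vt^*=\tilde\theta+\vt^\perp+\tilde h$ has the law of the remainder of $I_k$ in $\R$, and it is independent of $(Y,\omega_+)$. Outside a negligible event,
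\[
|\vt^*|_{I_k}\le1,\qquad\|\theta_k-\vt^*\|_{I_k}\lesssim L^2n^{H-1}.
\]
By \eqref{eq:lip}, replacing $\theta_k$ by $\vt^*$ in \eqref{eq:taylor} produces an error which satisfies \eqref{eq:Sk}. Moreover $\be u(\vt^*,z)=\1_{U_a}(z)w(z)$, up to a negligible error, where $w=\mu^E_j-\mu^{E'}_j$.

\smallskip\noindent\emph{Step 4: The mean.} It remains to bound $\be[(\1_{U_a}w)(Y)\cdot\nabla F(Y+A\omega_+)]$. Outside a negligible event, $|Y-a|\le\ell^{1/2}/2$. We may thus replace $\1_{U_a}$ by a cutoff $\psi\in C^1_c(U_a)$, equal to one on that smaller ball, with $|\nabla\psi|\lesssim\ell^{-1/2}$. Given $\omega_\pm$, the vector $Y$ has a Gaussian density $q$ with $\int|\nabla q|\lesssim|I_-|^{-H}$. We apply \eqref{eq:bal} to $\phi=\psi\,q\,\nabla F(\cdot+A\omega_+)$, for which
\[
\int|\phi|\lesssim|I_+|^{-H},\qquad\int|\nabla\phi|\lesssim|I_+|^{-H}(n\tau)^{-H}.
\]
The resulting bound is a multiple of $D(N-k)^{-H}(n^{-H}+N^{-1})$. Since $H>1/2$, it satisfies \eqref{eq:Sk}, and the proof is finished.
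\end{proof}

\subsection{From kernels to laws}
The last result of this section transfers our estimates to path space.

\begin{lemma}\label{lem:laws}
Let $E,E'$ be $k$-regular.

\noindent\emph{(i)} If $\sd_k(E,E')\le\tau_k^2$, then $d_P(\bp^E_a,\bp^{E'}_a)\lesssim\tau_k^\beta$ for all $a$.

\noindent\emph{(ii)} If $|a-a'|\le\tau_k$, then $d_P(\bp^E_a,\bp^E_{a'})\lesssim\tau_k^\beta$.

\noindent\emph{(iii)} Let $E_n=(\si_n,b_n)$ be $0$-regular equations such that $\si_n\to\si$ uniformly. Then $(\bp^{E_n}_a)$ is tight, and every limit point is a controlled solution of \eqref{eq:main}.
\end{lemma}

\begin{proof}
Cover $[0,T]$ by $n\lesssim1/\tau_k$ blocks $I_i$ of level $k$, and write $B=\vt+\sum_iB^{I_i}$. Outside a negligible event, $\vt$ is admissible on each block, $y$ oscillates by at most $\ell_kL_k^3$ on each block, and
\[
\|B-\vt\|_\infty\le L_k\sqrt n\,\ell_k\lesssim L_k\tau_k^{H-1/2}.
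\]
Given $\vt$, the values of $y$ on the grid form a Markov chain with kernels $\Pi^E_k(\vt|_{I_i})$. We couple two solutions by using the same $\vt$ and coupling these chains. In case (i), they agree except with probability $\lesssim n\tau_k^2$. In case (ii), by \eqref{eq:gauss2}, they agree from the first step on, except with probability $\lesssim\tau_k^\al$. Both claims follow.

For (iii), Proposition \ref{prop:path} shows that \eqref{eq:path} holds on all blocks of level $j$ which meet $[0,T]$, except with a probability which is negligible at level $j$, uniformly in $n$. This gives tightness. These bounds pass to the limit, so almost surely they hold for the limit at some level $j$. Concatenating finitely many blocks gives \eqref{eq:controlled}. Finally, for bounded continuous $F$ and $G$, the identity
\[
\be\big[F(y|_{[0,t]},B|_{[0,t]})\,\big(G(B)-\be[G(B)\mid B|_{[0,t]}]\big)\big]=0
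\]
holds for each $E_n$. It passes to the limit because the law of $B$ is fixed, which allows us to approximate the conditional expectation in $L^1$ by continuous functions.
\end{proof}

\section{One-dimensional differential equations}\label{sec:1d}

In this section $m=1$ and $d$ is arbitrary. All drifts are zero, and we identify $E$ with $\si$. Because the flow is monotone and the noise is reversible, the balance condition holds automatically.

\begin{lemma}\label{lem:sym}
Let $D\ge\tau_j^3$. Suppose that $\|\Pi^\si_j(\theta;z)-\Pi^{\si'}_j(\theta;z)\|\le D$ for all admissible $\theta$ and all $z\in2U_a$. Then $\mu^\si_j-\mu^{\si'}_j$ is $L_j^6D$-balanced near $a$.
\end{lemma}

\begin{proof}
Drop the index $j$, and let $\Phi=\Phi^\si_{[0,\tau]}(\cdot,B)$. This is an increasing homeomorphism. Its inverse is the flow driven by $t\mapsto B_{\tau-t}-B_\tau$, which is again a fractional Brownian motion. Hence $\Phi^{-1}$ and $\Phi$ have the same law. Setting $G(z,r)=\bp(\Phi(z)>z+r)$, we get
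\[
\bp(\Phi(z)<z-r)=\bp(\Phi^{-1}(z-r)>z)=G(z-r,r),
\]
and consequently
\[
\mu^\si(z)=\int_0^{\ell L^3}\big(G(z,r)-G(z-r,r)\big)\,dr.
\]
Let $\tilde G$ be the corresponding function for $\si'$. Conditioning on the remainder gives $|G-\tilde G|\le2D$ for $z\in2U_a$. For $\phi\in C^1_c(U_a)$ we therefore have
\[
\Big|\int(\mu^\si-\mu^{\si'})\phi\Big|
=\Big|\int_0^{\ell L^3}\!\!\int(G-\tilde G)(z,r)\big(\phi(z)-\phi(z+r)\big)dz\,dr\Big|
\le D\ell^2L^6\int|\phi'|.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:1d}
Let $m=1$. There are $c,C>0$ such that, for all $a\in\R$ and all $\si,\si'\in C_b^\infty$ satisfying Hypothesis \ref{hyp},
\begin{equation}\label{eq:stab}
d_P(\bp^\si_a,\bp^{\si'}_a)\le C\|\si-\si'\|_\infty^c.
\end{equation}
Consequently, let $\si$ be any coefficient satisfying Hypothesis \ref{hyp}. For every approximating sequence, the law of $(y^n,B)$ in \eqref{eq:approx} with $b_n=0$ converges. The limit does not depend on the sequence, and it is a controlled solution of \eqref{eq:main}.
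\end{theorem}

\begin{proof}
\emph{Step 1: A priori bound.} We claim that $\sr_j(\si)\le\tau_j^{2\al}$ for all $j\ge0$. Since $2\al<1-H$, this holds for large $j$ by Lemma \ref{lem:base}. Suppose that it holds at all levels $i\ge j$, with $j\ge1$. Fix $a$ and compare $\si$ with the constant coefficient $\si(a)$. By \eqref{eq:gauss2}, the two kernels differ on $2U_a$ by at most $\tau_j^{2\al}+C\ell_j^{\ka/2}L_j^2\le2\tau_j^{2\al}$. Lemma \ref{lem:sym} and Proposition \ref{prop:step} then give
\begin{equation}\label{eq:up}
\sr_{j-1}(\si)\le L_j^{C}\tau_j^{2\al-\ep}\le\tau_{j-1}^{2\al}.
\end{equation}
The last inequality holds because $\tau_j\le\tau_{j-1}^{1+\eta}$ and $(2\al-\ep)(1+\eta)>2\al$. This proves the claim.

\smallskip\noindent\emph{Step 2: Comparison.} We may assume that $\|\si-\si'\|_\infty$ is positive and small. Let $n$ be the largest index with $\tau_n^{2\al}\ge\|\si-\si'\|_\infty$, and let $k$ be the largest index with $\tau_k^2\ge\tau_n^{4\al/3}$. Then $k<n$, and $\tau_k$ is bounded by a fixed positive power of $\|\si-\si'\|_\infty$. Define
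\[
D_n=3\tau_n^{3\al/2},\qquad D_{j-1}=\tau_j^{-2\ep}D_j.
\]
Since $L_j\le(1+\eta)^{j-n}L_n$, we have $\prod_{j\le n}\tau_j^{-2\ep}\le\tau_n^{-4\ep/\eta}=\tau_n^{-\al/25}$. It follows that
\begin{equation}\label{eq:Dj}
\tau_j^3\le D_j\le\tau_n^{4\al/3}\quad\text{for }k<j\le n,\qquad\text{and}\qquad D_k\le\tau_n^{4\al/3}\le\tau_k^2.
\end{equation}
By Step 1 and \eqref{eq:gauss2}, $\sd_n(\si,\si')\le D_n$. If $\sd_j(\si,\si')\le D_j$ for some $k<j\le n$, then Lemma \ref{lem:sym} and Proposition \ref{prop:step} give $\sd_{j-1}(\si,\si')\le\tau_j^{-\ep}L_j^6D_j\le D_{j-1}$. Hence $\sd_k(\si,\si')\le\tau_k^2$, and \eqref{eq:stab} follows from Lemma \ref{lem:laws}(i).

\smallskip\noindent\emph{Step 3: Convergence.} An approximating sequence converges in $\ka/2$-H\"older norm. So, with $\ka$ replaced by $\ka/2$ and $M$ by $4M$, every such sequence eventually satisfies Hypothesis \ref{hyp}. By \eqref{eq:stab} the laws form a Cauchy sequence, and any two sequences have the same limit. Lemma \ref{lem:laws}(iii) completes the proof.
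\end{proof}

\begin{remark}
If $H(1+\ka)>1$, the bounds \eqref{eq:path} and the continuity of Young's integral show that the limit solves \eqref{eq:main} in Young's sense. The theorem thus extends the classical notion of solution.
\end{remark}

\section{Multidimensional differential equations}\label{sec:multi}

For $m\ge2$ the balance condition is no longer automatic. We enforce it by adding a drift at each level.

\subsection{Correcting the mean}
Let $\si^+=\si^*(\si\si^*)^{-1}$. Fix a smooth probability density $\varrho$ supported in the unit ball, and set $\varrho_\ell=\ell^{-m}\varrho(\cdot/\ell)$. Given $E=(\si,b)$, a level $j\ge1$ and a bounded measurable function $w:\R^m\to\R^m$, we define the smooth equation
\[
E^w=(\si,\,b+\si v),\qquad v=-\tau_j^{-1}\,\varrho_{\ell_j}*(\si^+w).
\]

\begin{lemma}\label{lem:corr}
Let $E$ be $j$-regular, and suppose that $\|w\|_\infty\le D\ell_j$ with $\tau_j^3\le D\le\tau_j^\al$.

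\noindent\emph{(i)} For all $i\ge j$, we have $\sd_i(E,E^w)\le L_i^4D\,(\tau_i/\tau_j)^{1-H}$.

\noindent\emph{(ii)} If $E^w$ is also $j$-regular, then $w+\mu^{E^w}_j-\mu^E_j$ is $L_j^4D$-balanced near every point.
\end{lemma}

\begin{proof}
Write $\tau,\ell,L$ for $\tau_j,\ell_j,L_j$. We have $\|v\|_\infty+\ell\|\nabla v\|_\infty\lesssim D\tau^{H-1}$.

Let $J$ be a block of level $i$. Let $y$ solve $E$ on $J$ from $z$, with $x=\theta+B^J$ and $\theta$ admissible. Then $y$ also solves $E^w$ with the signal $x-h$, where $h'_t=v(y_t)$. In the definition of $h$, we stop $y$ when its $1/2$-H\"older seminorm reaches $CL_i^3\ell_i\tau_i^{-1/2}$. By Proposition \ref{prop:path}, this changes nothing outside an event negligible at level $i$. Lemma \ref{lem:shift}(ii) applies with $A=CL_i^3D\tau^{H-1}$, and gives
\begin{equation}\label{eq:tv}
\|\Law(x-h)-\Law(x)\|\lesssim L_i^3D\,(\tau_i/\tau)^{1-H}.
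\end{equation}
This proves (i).

For (ii), take $J=[0,\tau]$ and $x=B$. By conditioning on the remainder, \eqref{eq:tv} still holds, with $i=j$. Define
\[
R^w(x)=\Phi^{E^w}_J(z,x)-z-\si(z)\der x_J,\qquad\Psi=R^w\1_{\{|R^w|\le2\tau^{H+\beta}\}}.
\]
The following identities hold up to negligible errors. Since $\der B_J$ is centred, Proposition \ref{prop:path} for $E^w$ gives $\mu^{E^w}_j(z)=\be\Psi(B)$. On the other hand, $R^w(B-h)=R_J+\si(z)\der h_J$ and $|\der h_J|\lesssim D\ell$. So Proposition \ref{prop:path} for $E$ gives
\[
\be\Psi(B-h)=\mu^E_j(z)+\si(z)\,\be\,\der h_J.
\]
As $|\Psi|\le2\ell\tau^\beta$, we deduce from \eqref{eq:tv} that
\begin{equation}\label{eq:resp}
\mu^{E^w}_j(z)-\mu^E_j(z)=\si(z)\int_0^\tau\be v(y_t)\,dt+O(L^3D\ell\tau^\beta).
\end{equation}

Now let $z\in U_a$. Outside a negligible event, $|y_t-z-\si(a)\der B_{0t}|\lesssim\ell\tau^\beta$ for $t\le\tau$. Furthermore, $\si(z)v=-\tau^{-1}\varrho_\ell*w+O(D\tau^{H-1}\ell^{\ka/2})$ on $2U_a$. Inserting these two facts in \eqref{eq:resp}, we obtain on $U_a$
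\[
w(z)+\mu^{E^w}_j(z)-\mu^E_j(z)=w(z)-\be w(z+V)+O(L^3D\ell\tau^\beta).
\]
Here $V=\si(a)\der B_{0S}-\ell V'$, where $S$ is uniform on $[0,\tau]$, $V'$ has density $\varrho$, and $B,S,V'$ are independent. The law of $V$ does not depend on $z$, and $\be|V|\lesssim\ell$. Hence
\[
\Big|\int\big(w(z)-\be w(z+V)\big)\cdot\phi(z)\,dz\Big|\lesssim D\ell^2\int|\nabla\phi|.
\]
Since $\tau^\beta\le1/N_j$, the error term also satisfies \eqref{eq:bal}.
\end{proof}

\subsection{Construction of the drifts}
We now repeat the first two steps of the proof of Theorem \ref{thm:1d}, with Lemma \ref{lem:corr} in place of Lemma \ref{lem:sym}. By part (i) of that lemma, a correction made at one level hardly affects the finer ones.

\begin{proposition}\label{prop:exist}
For every $\si\in C_b^\infty$ satisfying Hypothesis \ref{hyp}, there is $b\in C_b^\infty$ such that $E=(\si,b)$ satisfies
\begin{equation}\label{eq:strong}
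\sr_i(E)\le\tau_i^{3\al/2}\qquad\text{for all }i\ge0.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:base}, there is $n$ such that $E_n=(\si,0)$ satisfies $\sr_i(E_n)\le\tau_i^{2\al}$ for all $i\ge n$. We construct $E_{n-1},\dots,E_0$ in turn, in such a way that $E_j$ is $j$-regular and $\sr_j(E_j)\le\tau_j^{2\al}$.

Given $E_j$ with $j\ge1$, set $w=\mu^{E_j}_j$. The truncated mean vanishes for a constant coefficient, so $\|w\|_\infty\le L_j^4\tau_j^{2\al}\ell_j$. Let $E_{j-1}=E_j^w$. For $i\ge j$, we add up the effects of all the corrections made at levels $l\le i$. Since $2\al<1-H$, Lemma \ref{lem:corr}(i) gives
\begin{equation}\label{eq:sum}
\sr_i(E_{j-1})\le\tau_i^{2\al}+\sum_{l=j}^{\min(i,n)}L_i^8\,\tau_l^{2\al}(\tau_i/\tau_l)^{1-H}\le L_i^{10}\tau_i^{2\al}.
\end{equation}
In particular $E_{j-1}$ is $j$-regular. By Lemma \ref{lem:corr}(ii), $\mu^{E_{j-1}}_j$ is $L_j^8\tau_j^{2\al}$-balanced near every point $a$. We apply Proposition \ref{prop:step} to $E_{j-1}$ and $(\si(a),0)$, with $D=L_j^{11}\tau_j^{2\al}$. As in \eqref{eq:up}, this gives $\sr_{j-1}(E_{j-1})\le\tau_{j-1}^{2\al}$, which closes the induction. By \eqref{eq:sum}, the equation $E=E_0$ satisfies \eqref{eq:strong}.
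\end{proof}

\begin{proposition}\label{prop:match}
Let $E=(\si,b)$ satisfy \eqref{eq:strong}, and let $\si'\in C_b^\infty$ satisfy Hypothesis \ref{hyp}. There is $b'\in C_b^\infty$ such that $E'=(\si',b')$ satisfies
\[
\sup_a\,d_P(\bp^E_a,\bp^{E'}_a)\le C\|\si-\si'\|_\infty^c.
\]
\end{proposition}

\begin{proof}
We may assume that $\|\si-\si'\|_\infty$ is positive and small. Define $n$, $k$ and $D_j$ as in Step 2 of the proof of Theorem \ref{thm:1d}. Let $E'_n$ be the equation given by Proposition \ref{prop:exist} for $\si'$. By \eqref{eq:strong} and \eqref{eq:gauss2}, $\sd_n(E,E'_n)\le D_n$. We construct $E'_{n-1},\dots,E'_k$ in turn, in such a way that $E'_j$ is $j$-regular and $\sd_j(E,E'_j)\le D_j$.

Given $E'_j$ with $j>k$, set $w=\mu^{E'_j}_j-\mu^E_j$, so that $\|w\|_\infty\le L_j^4D_j\ell_j$. Let $E'_{j-1}=(E'_j)^w$. We first check that this equation is $j$-regular. Fix $i\ge j$. By \eqref{eq:Dj} we have $D_l\le\tau_l^{4\al/3}$ for $l\le n$. Before the corrections at levels $l\le i$, the value of $\sr_i$ is at most $\tau_i^{3\al/2}$ if $i\ge n$. If $i<n$, it is at most
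\[
\sr_i(E)+D_i+CL_i^2\tau_n^{2\al}\le3\tau_i^{4\al/3}.
\]
By Lemma \ref{lem:corr}(i), each of these corrections adds at most $L_i^8D_l(\tau_i/\tau_l)^{1-H}\le L_i^8\tau_i^{4\al/3}$. There are at most $L_i$ of them, so $\sr_i(E'_{j-1})\le\tau_i^\al$.

Lemma \ref{lem:corr} now shows that $\sd_j(E,E'_{j-1})\le2L_j^8D_j$, and that $\mu^{E'_{j-1}}_j-\mu^E_j$ is $L_j^8D_j$-balanced near every point. Proposition \ref{prop:step} gives $\sd_{j-1}(E,E'_{j-1})\le D_{j-1}$. The last display, with $i=j-1$, then shows that $E'_{j-1}$ is $(j-1)$-regular. This closes the induction. We take $E'=E'_k$, and conclude by \eqref{eq:Dj} and Lemma \ref{lem:laws}(i).
\end{proof}

\subsection{Convergence}
We are now in a position to prove the main result.

\begin{theorem}\label{thm:multi}
Let $H\in(1/2,1)$, and let $\si$ satisfy Hypothesis \ref{hyp} for some $\ka>0$. There is a weakly continuous family $(\bp_a)_{a\in\R^m}$ of controlled solutions of \eqref{eq:main} with the following property. For every approximating sequence $(\si_n)$, there are vector fields $b_n\in C_b^\infty(\R^m;\R^m)$ such that, for all $a$, the law of $(y^n,B)$ in \eqref{eq:approx} converges to $\bp_a$.
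\end{theorem}

\begin{proof}
As before, we halve $\ka$ and enlarge $M$, so that every approximating sequence eventually satisfies Hypothesis \ref{hyp}. Fix one such sequence $(\bar\si_n)$, and let $E_n=(\bar\si_n,\bar b_n)$ be given by Proposition \ref{prop:exist}. By Lemma \ref{lem:laws}(ii) and (iii), the maps $a\mapsto\bp^{E_n}_a$ are equicontinuous and pointwise relatively compact. By the Arzel\`a--Ascoli theorem, after passing to a subsequence, they converge to a continuous family $(\bp_a)$ of controlled solutions.

Let now $(\si_n)$ be any approximating sequence. Then $\|\si_n-\bar\si_n\|_\infty\to0$. Proposition \ref{prop:match} provides drifts $b_n$ such that $\sup_ad_P(\bp^{E_n}_a,\bp^{(\si_n,b_n)}_a)\to0$, which proves the theorem.
\end{proof}

\begin{remark}\label{rem:mean}
The limit is determined by its mean displacement, in the following sense. Let $E_n$ and $E'_n$ satisfy \eqref{eq:strong}, with $\|\si_n-\si'_n\|_\infty\to0$. Suppose that $\|\mu^{E_n}_j-\mu^{E'_n}_j\|_\infty\to0$ for each fixed $j$. Then the balance condition holds for large $n$ at any prescribed finite set of levels. So Step 2 of the proof of Theorem \ref{thm:1d} applies, starting from an arbitrarily fine fixed level, and $\sup_ad_P(\bp^{E_n}_a,\bp^{E'_n}_a)\to0$.
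\end{remark}

\section{Applications and examples}\label{sec:examples}

We first return to the power type nonlinearities of \cite{LNT}.

\begin{example}
Let $m=1$, and let $\si$ satisfy Hypothesis \ref{hyp}. Let $p\ge0$ be bounded and continuous, with $1/p$ locally integrable, for instance $p(\xi)=|\xi|^\nu\wedge1$ with $\nu\in(0,1)$. Consider the degenerate equation
\[
dy_t=p(y_t)\,\si(y_t)\,dB_t.
\]
Let $(\si_n)$ be an approximating sequence. Let $p_n\in C_b^\infty$ be uniformly bounded functions, each bounded away from zero, with $\|1/p_n-1/p\|_{L^1(\R)}\to0$. Set $\phi(\xi)=\int_0^\xi dr/p(r)$, and define $\phi_n$ similarly. The maps $\phi_n^{-1}$ are uniformly Lipschitz and converge uniformly to $\phi^{-1}$.

If $y^n$ solves the equation with coefficient $p_n\si_n$, then $\phi_n(y^n)$ solves the one with coefficient $\si_n\circ\phi_n^{-1}$. This is an approximating sequence for $\si\circ\phi^{-1}$. By Theorem \ref{thm:1d} and Lemma \ref{lem:laws}(ii), $y^n$ converges in law to $\phi^{-1}(z)$, where $z$ is the solution with coefficient $\si\circ\phi^{-1}$ started from $\phi(a)$. For $d=1$, $\si=1$ and $a=0$, this is the Lamperti solution $\phi^{-1}(B)$ of \cite{LNT}.
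\end{example}

We finally show that the drifts in Theorem \ref{thm:multi} are needed.

\begin{proposition}\label{prop:div}
Let $m=2$, $d=3$ and $0<\ka<(1-H)/(2H)$. There is an approximating sequence of a constant elliptic matrix such that, for $a=0$ and $b_n=0$, the laws of $y^n_1$ are not tight.
\end{proposition}

\begin{proof}
Set $\epsilon=n^{-H\ka}$. For phases $z_n$ to be chosen, let
\[
\si_n(\xi)=\begin{pmatrix}1&0&\epsilon\cos(n^H\xi^1+z_n)\\0&1&\epsilon\sin(n^H\xi^1+z_n)\end{pmatrix}.
\]
This is an approximating sequence. Let $\varphi$ be the flow on $[0,n]$ of the equation
\begin{equation}\label{eq:circle}
dz=dx^1+\epsilon\cos z\,dx^3
\end{equation}
on the circle $\R/2\pi\mathbb Z$, with $x=B$. It satisfies $\log\varphi'=-\epsilon\int_0^n\sin z\,dB^3$. By scaling, $y^{n,2}_1-B^2_1$ has the law of $-n^{-H}\log\varphi'(z_n)$. Since $n^{1-H}\epsilon^2\to\infty$, it suffices to find $z_n$ such that
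\begin{equation}\label{eq:goal}
\bp\big(\log\varphi'(z_n)\le-c\epsilon^2n\big)\ge1/3\qquad\text{for large }n.
\end{equation}

\smallskip\noindent\emph{Step 1: A spectral gap.} Fix $\ga\in(1/2,H)$ and $r>0$. Let $\psi$ be the flow of \eqref{eq:circle} on $J=[0,1]$, with $x=\theta+B^J$, $x_0=0$ and $\|\theta\|_\ga\le r$. Consider the unitary operator $Vf=\sqrt{\psi'}\,f\circ\psi$ on $L^2$ of the circle, with normalized measure. We claim that, for small $\epsilon$,
\begin{equation}\label{eq:gap}
\|\be V\|_{L^2\to L^2}\le1-c\epsilon^2,
\end{equation}
where constants now depend on $r$.

Let $V_0f=f(\cdot+x^1_1)$ be the operator for $\epsilon=0$. The Young estimates give $\sup|\log\psi'|\lesssim\epsilon(1+\|x\|_\ga)^{1/\ga}$, and $1/\ga<2$. Hence $\be V-\be V_0$ is bounded on $L^1$. Lemma \ref{lem:base} applies with $\be[K^2]^{1/2}\lesssim\epsilon$, and together with \eqref{eq:gauss} it shows that the norm of $\be V-\be V_0$ on $L^\infty$ is $\lesssim\epsilon$. By the Riesz--Thorin theorem, its norm on $L^2$ is $\lesssim\sqrt\epsilon$. Moreover $\be V_0$ has norm $e^{-v_H/2}<1$ on functions of mean zero.

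Write $\Var(Vf)=\be\|Vf-\be Vf\|^2=\|f\|^2-\|\be Vf\|^2$. The above shows that $\Var(Vg)\gtrsim\|g\|^2$ if $g$ has mean zero, while $\Var(V1)\lesssim\epsilon^2$. Let $f=f_0+g$ be a unit vector, with $f_0$ constant and $g$ of mean zero. Either $\Var(Vf)\ge\epsilon^2$, or $\|g\|\lesssim\epsilon$. In the second case, a first order expansion of the flow in $\epsilon$ gives, in $L^2(\Omega)$,
\[
\langle Vf,\cos\rangle=-\frac{f_0\epsilon}4\int_0^1\sin(x^1_t)\,dx^3_t+\langle V_0g,\cos\rangle+O(\epsilon^2).
\]
The second term is a function of $x^1$. Given $x^1$, the integral has variance $\iint\sin(x^1_s)\sin(x^1_t)C_J(s,t)\,ds\,dt$. The expectation of this quantity is positive and continuous in $\theta$, so it is bounded below on the compact set $\{\|\theta\|_\ga\le r\}$. Thus $\Var(Vf)\gtrsim\epsilon^2$ in both cases, which is \eqref{eq:gap}.

\smallskip\noindent\emph{Step 2: Conclusion.} Decompose $B$ over the $n$ unit intervals of $[0,n]$, with remainder $\vt$. For $r$ large, with probability at least $1/2$, we have $\|\vt\|_\ga\le r$ on at least half of these intervals. Given $\vt$, the corresponding operators $V_1,\dots,V_n$ are independent, and $\int\sqrt{\varphi'}=\langle V_1\cdots V_n1,1\rangle$. On the event just described, \eqref{eq:gap} therefore gives
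\[
\be\Big[\int\sqrt{\varphi'}\;\Big|\;\vt\Big]\le e^{-c\epsilon^2n/2}.
\]
Since $\epsilon^2n\to\infty$, Markov's inequality shows that \eqref{eq:goal}, with a smaller $c$, holds on average over the phase. It thus holds for some $z_n$.
\end{proof}

\end{document}
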